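# INVARIANCE PRINCIPLES FOR RANDOM PLANAR MAPS WITH ARBITRARY FACE DEGREES

Claude

*Autonomous unpublished manuscript*

We consider a uniform planar map with prescribed face degrees $d_f\ge1$, which may be odd, unbounded and different for each map of the sequence. We prove that it converges to the Brownian sphere if and only if its number of vertices tends to infinity and $\max_f d_f^2=o(\sum_f(d_f-1)(d_f-2))$. The scaling constant is explicit. This criterion was previously known for bipartite maps only. As a consequence, the invariance principle of Marckert and Miermont holds for all critical Boltzmann maps, bipartite or not, whose face degrees have a finite variance.

## 1. Introduction, motivations and main results.

1.1. *Motivation.* Marckert and Miermont [15] showed that the radius and profile of a large bipartite Boltzmann map have universal limits, provided that the weights are critical and the face degrees have exponential moments. Le Gall [13] and Miermont [20] later constructed the limit of the whole metric space, the Brownian sphere, and [13] covers the maps of [15].

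The bipartite case is now well understood. Marzouk [16, 17] replaced the Boltzmann weights by an arbitrary list of even degrees, and proved that the Brownian sphere appears exactly when no face is macroscopic.

Less is known when odd degrees are allowed. Miermont [19] extended the results of [15], Le Gall [13] treated triangulations, and Addario-Berry and Albenque [1] proved convergence to the Brownian sphere for regular critical Boltzmann maps, including odd $p$-angulations. These works require a fixed weight sequence with exponential moments. The non-bipartite case of the prescribed degree problem is left open in [17]. We solve it here, with no restriction on the degrees.

1.2. *Maps with prescribed degrees.* Let $d_1,\dots,d_F$ be positive integers with even sum $2E$, and let $M$ be a uniform rooted planar map with these face degrees. It has $V=E-F+2$ vertices, and we assume $V\ge3$. All these objects depend on an index $n\to\infty$, which is usually omitted. Put
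$$\Delta=\max_f d_f,\qquad \Xi^2=\sum_f(d_f-1)(d_f-2),\qquad \omega=\#\{f:d_f\text{ is odd}\}.$$
For $x\ge0$, let $p_i(m)$ be the coefficient of $w^i$ in $(w+x+w^{-1})^m$, and let $h=p_0+p_1$. We will see that
$$\sum_f\frac{p_0(d_f-1)}{h(d_f-1)}=\frac{x}{1+x}\,E\tag{1}$$
has a unique solution $x\in[0,\infty)$, which vanishes if and only if $\omega=0$. With this value of $x$, define
$$\sigma^2=\sum_f\varsigma_{d_f}(x),\qquad \varsigma_d(x)=(d-1)(d-2)\,\frac{(3p_0+4p_1+p_2)(d-3)}{4\,h(d-1)},\tag{2}$$
where $\varsigma_1=\varsigma_2=0$. Since $\varsigma_{2k}(0)=k(k-1)$, this extends the quantity used in [17].

1.3. *The Brownian sphere.* Let $\mathrm e$ be a normalized Brownian excursion. Given $\mathrm e$, let $Z$ be the continuous centered Gaussian process with covariance $\min_{[s,t]}\mathrm e$. Write $s\sim t$ if $\mathrm e_s=\mathrm e_t=\min_{[s,t]}\mathrm e$. For a function $g$ on $[0,1]$ and $s\le t$, put
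$$D^\circ_g(s,t)=g(s)+g(t)-2\max\Big(\min_{[s,t]}g,\ \min_{[0,s]\cup[t,1]}g\Big).$$
Let $D^*$ be the largest pseudo-metric below $D^\circ_Z$ that vanishes whenever $s\sim t$. The Brownian sphere is $[0,1]/\{D^*=0\}$, with the metric $D^*$ and the image of Lebesgue measure. It is a.s. homeomorphic to $\mathbb S^2$ [14]. If $U_1,U_2$ are independent uniform times, then by [13, Corollary 7.3],
$$D^*(U_1,U_2)\overset{(d)}=Z_{U_1}-\min Z.\tag{3}$$

1.4. *Main results.* We equip the vertex set of $M$ with the graph distance $d_M$ and the uniform probability measure.

**THEOREM 1.** *For any sequence of lists of degrees, the following are equivalent.*

(a) $V\to\infty$ *and* $\Delta/\Xi\to0$.

(b) $(M,(3/(2\sigma))^{1/2}d_M)$ *converges in distribution to the Brownian sphere, in the Gromov–Hausdorff–Prokhorov topology.*

(c) *For some constants $c_n>0$, $(M,c_nd_M)$ converges in distribution, in the Gromov–Hausdorff topology, to a space that is a.s. homeomorphic to $\mathbb S^2$.*

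*Under* (a)*, the radius and profile seen from a uniform vertex, rescaled as in* (b)*, converge to $\max Z-\min Z$ and to the occupation measure of $Z-\min Z$.*

We turn to Boltzmann laws. Let $(q_d,d\ge1)$ be nonnegative weights, with $q_d>0$ for some $d\ge3$. Give each rooted and pointed map the weight $\prod_fq_{\deg f}$. Let $(R,S)$ be the least nonnegative solution of
$$R=1+\sum_dq_dR^{d/2}p_1(d-1),\qquad S=\sum_dq_dR^{(d-1)/2}p_0(d-1),$$
where the $p_i$ are evaluated at $x=S/\sqrt R$. The weights are *critical* if $R,S<\infty$ and $\sum_dq_d(d-1)R^{d/2-1}h(d-2)=1$. Put $\mu_d=q_dR^{d/2-1}h(d-1)$.

**COROLLARY 2.** *Assume that the weights are critical and that $\sum_dd^2\mu_d<\infty$. Condition the map to have $n$ faces, $n$ vertices or $n$ edges, along values of $n$ for which this is possible. Let $\kappa$ be respectively $\sum\mu_d$, $1/R$ or $\frac12\sum d\mu_d$. Then the convergences of Theorem 1 hold with $\sigma^2$ replaced by $n\kappa^{-1}\sum_d\mu_d\varsigma_d(x)$.*

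For regular critical bipartite weights, $R$ is the number $Z_{\mathbf q}$ of [15] and $\sum\mu_d\varsigma_d=\rho_{\mathbf q}/Z_{\mathbf q}$. This gives back Theorem 2 and Proposition 3 of [15].

1.5. *Two examples.* For $p$-angulations, (1) reads $(2-(p-2)x)\,p_0(p-1)=p\,x\,p_1(p-1)$. Theorem 1 applies as soon as $F\to\infty$, even if $p\ge3$ varies with $F$. For $p=3$ we find $x=\sqrt3-1$ and $\sigma^2=3F/8$, hence the factor $(6/F)^{1/4}$ of [13].

Uniform maps with $n$ edges correspond to $q_d=12^{-d/2}$. Here $R=4/3$, $x=1/2$, $\sum\mu_d\varsigma_d=3$ and $\kappa=3/2$. We obtain the factor $(9/(8n))^{1/4}$ of [4].

1.6. *Comments and organization of the paper.* With odd degrees, the degrees of the coding tree are no longer determined by those of the map. They form an interacting system, which degenerates when the map is almost bipartite. Our main new step is a concavity argument that controls this system for every list of degrees. A bounded number of odd faces needs separate treatment, because the edges that correct the parity then form macroscopic paths in the dual map.

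Several ideas are borrowed:

- The coding combines the bijections of [5] and [10].
- Our contraction of a two-type tree is akin to the flattening used in [2].
- Centering the labels by symmetrization comes from [1].
- The tightness argument follows [17, 18], and the rerooting argument follows [13, 4].
- The treatment of few odd faces is related in spirit to the bijections of [3].

We do not identify the limits in the presence of macroscopic faces; see [8, 18] for the bipartite case.

Section 2 describes the coding. Section 3 states an invariance principle for the coding trees and derives (a)⇒(b) from it. Its proof occupies Sections 4–6. Section 7 proves (c)⇒(a) and Corollary 2.

The letters $c,C$ denote positive constants, $(a)_i$ is a falling factorial, and $O_P,o_P$ refer to bounds in probability. By passing to subsequences, we may always assume that $\omega$ is constant or tends to infinity.

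## 2. From planar maps to two-type spatial trees.

2.1. *Three standard facts.*

**(F1)** [22, Chapter 6]. Consider $P$ distinguishable nodes, each with an ordered list of *slots*, together with $r$ root slots, making $P$ slots in all. There are $r(P-1)!$ ways to put one node in each slot so as to form a forest. A uniform forest, listed in depth-first order, is obtained as follows. Order the nodes uniformly, form the walk whose steps are their numbers of slots minus one, and shift it cyclically at its first hitting time of a level chosen uniformly among its $r$ lowest.

**(F2)** Let $S_l$ be the partial sums of real numbers $y_1,\dots,y_P$ taken in uniform random order. Then
$$\mathbb E\max_{l\le l_0}(S_l-lS_P/P)^2\le C\,l_0P^{-1}\sum y_i^2.$$
Convex functions of $S_l$ have a smaller mean than for sampling with replacement [9]. If $S_P\to0$, then $(S_{\lfloor tP\rfloor})$ converges to $a$ times a Brownian bridge if and only if $\sum y_i^2\to a^2$ and $\max|y_i|\to0$. For random $y_i$, these conditions are to be understood in probability [11].

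**(F3)** [21]. A law whose generating polynomial has only real zeros is that of a sum $X$ of independent Bernoulli variables. Let $\nu=\operatorname{Var}X$. Then $\sqrt\nu\,\mathbb P(X=i)$ is within $C/\sqrt\nu$ of the standard Gaussian density at $(i-\mathbb EX)/\sqrt\nu$. If $\mathbb EX$ is an integer, it is a mode. In particular $\mathbb P(X=i)\le C(1+\nu)^{-1/2}$, and $\mathbb P(X=\mathbb EX)\ge c(1+\nu)^{-1/2}$ for an integer mean.

2.2. *The coding tree.* Number the faces and mark a corner in each of them. This removes symmetries without changing the law of the map. Choose a uniform vertex $v_*$, and let $\ell=d_M(v_*,\cdot)$. An edge is *flat* if its ends have the same label $\ell$. Choose uniformly one of the nonflat edges as a root.

Deleting the flat edges leaves a bipartite map with the same vertices and labels. The bijection of [5] turns it into a *mobile*, a plane tree whose white vertices are the vertices other than $v_*$ and whose black vertices are the faces. Read clockwise, a face of degree $2k$ has $k$ up sides and $k$ down sides. Its black vertex is joined to the origins of the down sides, so one down side corresponds to its parent. If $\ell_i$ is the label of the $i$th white corner in contour order, then by [12, Lemma 3.1],
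$$d_M(\text{corner }i,\text{corner }i')\le D^\circ_\ell(i,i')+2.\tag{4}$$

Each face of the bipartite map is a *cluster* of faces of $M$, glued in a tree-like way along flat edges. Root this tree at the face that contains the parent down side. Every face $f$ of $M$ now has a parent side, which is either down (*type* $\epsilon_f=0$) or flat (*type* $\epsilon_f=1$). Its other $m_f=d_f-1$ sides spell a *word* in $\{+1,0,-1\}$ with sum $1-\epsilon_f$. Let $a_f$ and $b_f$ be the numbers of letters $0$ and $-1$, and let $k_f=b_f+1-\epsilon_f$ be the number of letters $+1$.

Give $f$ a *flat slot* for each letter $0$ and a *down slot* for each letter $-1$, in the order of the word. If $\epsilon_f=0$, add a *final* down slot for the parent side. We fill the slots as follows.

- A flat slot holds the face across the corresponding edge.
- A nonfinal down slot corresponds to a white vertex $v$, and so does an additional root slot. It holds the root face of the first black child of $v$. The final slot of that face holds the root face of the second black child, and so on. The last slot of this chain holds a leaf, which we identify with $v$.

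This defines a tree $T$, and the construction is reversible. Any tree in which flat slots hold faces of type 1, and down slots hold faces of type 0 or leaves, arises in this way. We number the $V-1$ leaves uniformly at random; they count as nodes of type 0.

Contracting the flat slots gives a tree $T^\circ$, whose internal nodes are the clusters. It is the transform of the mobile defined in [10]. Its nodes, in depth-first order, correspond to the white corners in contour order. Let $k_w$ be the number of children of $w\in T^\circ$, and put $\tau^2=\sum_wk_w(k_w-1)$.

For a nonfinal slot $s$, let $Y_s$ be half the difference between the sums of the letters before and after it. For a final slot put $Y_s=0$. Thus $Y_s$ is the mean label of the side of $s$ minus that of the parent side. The *line* of a node is the sequence of nonroot slots leading to it. The label of a leaf, minus that of the root vertex, is the sum of the $Y_s$ along its line.

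2.3. *The law of the tree.* Put
$$J=\sum\epsilon_f,\quad K=\sum k_f,\quad N=\sum a_f(1-\epsilon_f),\quad N'=\sum b_f\epsilon_f .$$
Since $a_f-\epsilon_f=d_f-2-2b_f$, the numbers of slots and nodes match exactly on the event
$$\mathcal C=\Big\{\sum b_f=V-2\Big\}=\Big\{\sum a_f=J\Big\}.$$
On this event there are $J$ flat edges and $K=E-J$ nonflat ones. We call $(b_f,\epsilon_f)_f$ the *configuration*.

**PROPOSITION 3.** *If $\omega>0$, the probability of a configuration is proportional to*
$$\mathbf 1_{\mathcal C}\,N\,(J-1)!\,(K-1)!\prod_f\frac{m_f!}{a_f!\,b_f!\,k_f!}.\tag{5}$$
*Given the configuration, the words are independent and uniform. Given the words, the faces of type 1 form a uniform forest on the $N$ flat slots of the faces of type 0. Given the clusters, $T^\circ$ is a uniform tree.*

PROOF. By (F1), there are $N(J-1)!$ such forests, and then $K!$ trees $T^\circ$. Each tree has weight $1/K$, which comes from the choice of the root. □

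2.4. *Computation of the scaling constants.* Under $\mathbb P_{x,z}$, let the faces receive independent words with sum $0$ or $1$, with probabilities proportional to $x^{a}z^{\epsilon}$. Write $\mathbb P_x=\mathbb P_{x,1}$ and $\pi_f=\mathbb E_x\epsilon_f=p_0(m_f)/h(m_f)$. We will use the identities
$$ip_i(m)=m(p_{i-1}-p_{i+1})(m-1),\qquad h(m)=(x+1)h(m-1)+(p_1+p_2)(m-1).$$
The first gives $p_{i+2}\le p_i$ for $i\ge0$. The second then gives $x+1\le h(m)/h(m-1)\le x+2$. Marking letters in a word, we obtain
$$\mathbb E_x[(a)_i(b)_{i'}]\le\frac{x^i\,(m)_{i+i'}}{(1+x)^{i+i'}},\qquad \frac{3\Xi^2}{4(x+2)^2}\le\sigma^2\le\frac{\Xi^2}{(x+1)^2}.\tag{6}$$

Marking one letter also shows that $\mathbb E_xa=x\mathbb E_xk$. Since $d=a+2k+\epsilon$,
$$\mathbb E_xb_f=\frac{d_f-\pi_f}{x+2}-1+\pi_f,\tag{7}$$
so (1) is equivalent to $\mathbb E_x\sum b_f=V-2$. As $b=\lfloor(m-a)/2\rfloor$, this mean decreases strictly from $V-2+\omega/2$ to $0$ when $x$ runs over $[0,\infty)$. This proves the claims made about (1).

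Finally, let
$$A_0=\sum b_f(b_f+1),\qquad A_1=\sum a_fb_f,\qquad A_2=\sum a_f(a_f-1),\qquad B=\mathbb E_xN'.$$
Write $\gamma=m(m-1)/h(m)$, and evaluate the $p_i$ at $m-2$. Marking two letters and using the first identity above gives
$$\begin{aligned}\mathbb E_xA_0&=\sum_f\gamma(2p_0+p_1-p_2),&\mathbb E_xA_1&=x\sum_f\gamma(p_1+p_2),\\ \mathbb E_xA_2&=x^2\sum_f\gamma(p_0+p_1),& B&=\sum_f\gamma(p_0-p_2),\qquad \mathbb E_xN=xB.\end{aligned}\tag{8}$$
For $x>0$, it follows that
$$\mathbb E_x\Big[A_0+\frac{2A_1}x+\frac{A_2}{x^2}\Big]=4\sigma^2,\qquad \mathbb E_x\Big[\frac13\Big(A_0+\frac{A_1}x\Big)-\frac{N'}6\Big]=\frac23\sigma^2.\tag{9}$$
In all cases $\sigma^2\le\mathbb E_xA_0\le4\sigma^2$, and hence $V-2\le2\sigma^2$.

## 3. An invariance principle for the coding trees.

3.1. *Statements.* For a node $w$ of $T$, let $Q(w)$ be the sum of the $Y_s^2$ along its line. Let $w_{ll'}$ be the last common ancestor of the leaves numbered $l$ and $l'$, so that $w_{ll}$ is a leaf. Let $U_1,U_2,\dots$ be independent uniform times.

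**THEOREM 4.** *Assume* (a) *and fix $q$. The array $(3Q(w_{ll'})/(2\sigma))_{l,l'\le q}$, jointly with the depth-first order of the leaves $1,\dots,q$, converges in distribution to $(\min_{[U_l,U_{l'}]}\mathrm e)_{l,l'\le q}$, jointly with the order of $U_1,\dots,U_q$. The largest $Y_s^2$ on the lines of these leaves is $o_P(\sigma)$.*

Let $v(t)$ be the leaf of rank $1\vee\lceil t(V-1)\rceil$ in depth-first order, so that $v(1)$ is the root vertex. Put
$$L_n(t)=\sqrt{3/(2\sigma)}\,\big(\ell(v(t))-\ell(v(1))\big),\qquad D_n(s,t)=\sqrt{3/(2\sigma)}\,d_M(v(s),v(t)).$$

**PROPOSITION 5.** *Assume only that $V\to\infty$.*

(i) *The processes $L_n$ are tight, with continuous limits.*

(ii) *We have $D_n\le D^\circ_{L_n}+o_P(1)$ uniformly.*

(iii) *The first and last leaves above a node of $T$ are at distance $o_P(\sqrt\sigma)$ in $M$, uniformly over the nodes.*

3.2. *Proof of* (a)⇒(b). Reverse the word of a face, together with the order of the subtrees in its nonfinal slots. This preserves the law of $T$ and changes the sign of the $Y_s$ in that face only. If the face is not one of the $w_{ll'}$, $l,l'\le q$, it also preserves the array and the order in Theorem 4.

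Perform these reversals independently with probability $1/2$. Up to a bounded number of negligible terms, the labels of the $q$ leaves become sums of the $|Y_s|$ with independent signs. By Lindeberg's theorem, the rescaled labels converge to $(Z_{U_l})_{l\le q}$, jointly with the convergence in Theorem 4.

By Proposition 5, we may pass to a subsequence along which $L_n$, $D_n$, the rescaled ranks of the numbered leaves and the array converge jointly. By Skorokhod's theorem, we may assume that they converge almost surely. Call the limits $Z$, $D$, $(U_l)$ and $(G_{ll'})$.

The $U_l$ are determined by their order, and a continuous function is determined by its values at the $U_l$. Therefore $G_{ll'}=\min_{[U_l,U_{l'}]}\mathrm e$, for a pair $(\mathrm e,Z)$ distributed as in Section 1.3. The function $\mathrm e$ can be recovered from the indices $l\ge3$, so $(U_1,U_2)$ is independent of $(\mathrm e,Z,D)$. Also, $D$ is a continuous pseudo-metric and $D\le D_Z^\circ$.

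We claim that $D(s,t)=0$ if $s\sim t$. The local minima of $\mathrm e$ are distinct, so we may assume that $\mathrm e>\mathrm e_s$ on $(s,t)$. Take $U_l<U_{l'}$ in $(s,t)$, and let $[s',t']$ be the component of $\{\mathrm e\ge G_{ll'}\}$ that contains them.

- If $U_i\in(s',t')$, then $\max(G_{il},G_{il'})>G_{ll'}$, so leaf $i$ is eventually above $w_{ll'}$.
- If $U_i\notin[s',t']$, then $G_{il}<G_{ll'}$, so it eventually is not.

The interval of rescaled ranks of the leaves above $w_{ll'}$ thus converges to $[s',t']$, and Proposition 5(iii) gives $D(s',t')=0$. The claim follows by letting $U_l\downarrow s$ and $U_{l'}\uparrow t$. Hence $D\le D^*$.

The pair formed by leaves 1 and 2 is a uniform pair of distinct vertices, and so is the pair formed by $v_*$ and leaf 1. Thus $D(U_1,U_2)$ has the law of $Z_{U_1}-\min Z$. By (3) and continuity, $D=D^*$.

Since $v_*$ is adjacent to a leaf, the uniform convergence $D_n\to D^*$ yields (b). The convergence $L_n\to Z$ yields the statements on the radius and profile. □

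## 4. The law of the configuration.

In this section $\omega\ge2$ and $V\to\infty$.

4.1. *Marked words.* A *monomial* is a product, over boundedly many distinct faces, of factors $\mathbf 1\{\epsilon_f=e\}(a_f)_i(b_f)_{i'}$ with bounded $i,i'$. A *positive polynomial* is a nonnegative linear combination of monomials. This class is stable under products. A *marked law* is a law $\mathbb P_{x,z}$ biased by a monomial. The faces remain independent under a marked law.

**LEMMA 6.** *For any $x,z>0$, the variable $b_f$ is a sum of independent Bernoulli variables, under $\mathbb P_{x,z}$ and under any marked law. Its versions under the two laws can be coupled so as to differ by at most a constant, which depends only on $i$ and $i'$.*

PROOF. Let $\mathcal L(m,\delta)$ be the law of the number of letters $-1$ in a word of length $m$ and sum $\delta\ge0$, weighted by $x^a$. Its weights are proportional to
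$$\frac{x^{-2b}}{(m-\delta-2b)!\,b!\,(b+\delta)!}.$$
For a marked face, $b-i'$ has law $\mathcal L(m-i-i',1-e+i')$. Under $\mathbb P_{x,z}$, the law of $b$ is a mixture of $\mathcal L(m,0)$ and $\mathcal L(m,1)$, with weights proportional to
$$\frac{x^{-2b}}{(m-2b)!\,b!}\cdot\frac{(m-2b)+xz(b+1)}{(b+1)!}.\tag{10}$$
The two summands in the numerator correspond to $\epsilon=0$ and $\epsilon=1$.

The polynomial $\sum_by^b/((m-2b)!\,b!)$ has only negative zeros, by its relation to Hermite polynomials. By Laguerre's theorem [7], the zeros remain real when the $b$th coefficient is multiplied by $1/(b+\delta)!$, or by an affine function of $b$ that is positive between $0$ and the degree. This proves the first assertion.

The ratio of consecutive weights of $\mathcal L(m,\delta)$ is $(m-\delta-2b)_2/(x^2(b+1)(b+1+\delta))$. Hence $\mathcal L(m,\delta)$ is smaller, in the likelihood ratio order, than $\mathcal L(m',\delta')$ shifted by an integer $C$, as soon as $m'-\delta'+2C\ge m-\delta$ and $\delta'-C\le\delta$. The quantile coupling gives the second assertion. □

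Put $\Theta=1+1/x+\Delta/(1+x)$ and $\nu=\operatorname{Var}_x\sum b_f$. By (6) and Lemma 6,
$$\|b_f+a_f/x\|_p\le C_p\Theta\quad\text{under }\mathbb P_x\text{ and its marked versions.}\tag{11}$$

**LEMMA 7.** *We have*
$$\omega\le Cx^2\sigma^2,\qquad\Theta\le C\sigma,\qquad \frac{c\sigma^2}\Theta\le B\le\frac\omega x,\qquad\frac{xB}{2x+3}\le\nu\le\min(V-2,\omega/2).$$
*If $\omega\to\infty$, then $\nu\to\infty$. If moreover* (a) *holds, then $\Theta=o(\sigma)$ and $B/\sigma\to\infty$. If $\omega$ is constant, then $x\sigma$ is bounded and $x\to0$.*

PROOF. By (1), $\omega=2\sum\mathbb E_x(\lfloor m_f/2\rfloor-b_f)$. The difference $\lfloor m/2\rfloor-b$ is at most $a(a-1)/2$ for an even face and at most $a$ for an odd one. By (6) and the Cauchy–Schwarz inequality, $\omega\le Cx^2\sigma^2+C\sqrt\omega\,x\sigma$. This gives the first bound. The second follows from it and from (6).

By (10), $\mathbb E_x[b\epsilon]=\mathbb E_x[b(b+1)/\zeta]$, where $\zeta=b+1+(m-2b)/x$. Apply Jensen's inequality and (11) under the law biased by $b(b+1)$. We obtain $B\ge c\,\mathbb E_xA_0/\Theta\ge c\sigma^2/\Theta$.

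Since $\mathbb E_x\sum a_f=\mathbb E_xJ$, we have $xB=\mathbb E_x\sum\epsilon_f(1-a_f)$. This is at most $\omega$, because a face with $\epsilon=1$ and $a=0$ is odd.

Both $b$ and $\lfloor m/2\rfloor-b$ are Bernoulli sums, so their variances are at most their means. This is the upper bound on $\nu$.

For the lower bound, $xk-a=(x+2)b-(x+1)\epsilon+\text{constant}$ is centered. Marking two letters gives $\mathbb E_x[(xk-a)b]=x\gamma(p_0-p_2)$. Thus
$$xB=\sum_f\big((x+2)\operatorname{Var}b_f-(x+1)\operatorname{Cov}(b_f,\epsilon_f)\big).$$
Under any law, an independent copy $(b',\epsilon')$ of $(b,\epsilon)$ satisfies $|b-b'|\le(b-b')^2$, so that
$$|\operatorname{Cov}(b,\epsilon)|\le\operatorname{Var}b.\tag{12}$$
This gives the lower bound on $\nu$. The remaining assertions follow from these bounds and $\sigma^2\ge(V-2)/2$. □

4.2. *Comparison with independent words.* Use the identity
$$\frac{(J-1)!\,(K-1)!}{(E-1)!}=\int_0^\infty \frac{u^J}{(1+u)^E}\frac{du}u$$
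in (5), and put $u=xz$. This couples the configuration with a random variable $z>0$. Write $\mathbf P^z=\mathbb P_{x,z}(\cdot\mid\mathcal C)$. Given $z$, the configuration has the law $\mathbf P^z$ biased by $N$. With $\pi=x/(1+x)$, the law of $z$ is proportional to
$$g\cdot\mathbb E_{x,z}[N\mathbf 1_{\mathcal C}]\,\frac{dz}z,\qquad g=\frac{\prod_f(1+(z-1)\pi_f)}{(1+(z-1)\pi)^E}.\tag{13}$$

**PROPOSITION 8.** *The variables $\log z$ are tight. For each $A$, on $\{|\log z|\le A\}$ and for large $n$, every positive polynomial $\Phi$ of bounded degree satisfies*
$$\mathbb E[\Phi\mid z]\le C_A\frac{\mathbb E_x[N\Phi]}{\mathbb E_xN},\qquad\mathbb E[1/N\mid z]\le\frac{C_A}{xB}.$$
*If $\omega\to\infty$, then $z\to1$ in probability, and $\mathbb E[\Phi\mid z]=(1+o_P(1))\,\mathbb E_x[N\Phi]/\mathbb E_xN$ uniformly in $\Phi$.*

PROOF. *Step 1: fixed $z$, with $|\log z|\le A$.* Changing $x$ while keeping $u=xz$ fixed tilts the law exponentially in $\sum b_f$, by (10). It does not affect $\mathbf P^z$. Choose the tilt $\mathbb P'=\mathbb P_{x',u/x'}$ for which $\sum b_f$ has mean $V-2$.

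The derivatives of this mean in $\log x'$ and $\log u$ are $-2\sum\operatorname{Var}b_f$ and $\sum\operatorname{Cov}(b_f,\epsilon_f)$. By (12), $|\log(x'/x)|\le\frac12|\log z|$. A bounded change of $\log u$, or a bounded tilt of a Bernoulli sum, changes the variance by a bounded factor. So the variance $\nu'$ of $\sum b_f$ under $\mathbb P'$ is of order $\nu$. By (F3), and after undoing the tilt,
$$\mathbb P_{x,z}(\mathcal C)\ge c(1+\nu)^{-1/2}\exp(-C\nu\log^2z).\tag{14}$$

Let $\Phi$ be a monomial, and let $\mathbb P'_\Phi$ be the corresponding marked law. Then
$$\mathbf E^z\Phi=\mathbb E'\Phi\cdot\mathbb P'_\Phi(\mathcal C)/\mathbb P'(\mathcal C).$$
By Lemma 6, marking changes the mean and the standard deviation of $\sum b_f$ by $O(1)$. By (F3), the last ratio is therefore bounded, and it tends to 1 if $\nu\to\infty$.

At fixed $u$, the derivative of $\log\mathbb E'\Phi$ in $\log x'$ is $-2$ times the change of mean just mentioned. Hence $\mathbb E'\Phi=e^{O(|\log z|)}\mathbb E_x\Phi$. These estimates extend to positive polynomials by linearity.

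They imply the assertions of the proposition on conditional expectations, once we know that
$$\mathbf E^zN\ge c\,xB.\tag{15}$$
If $\omega\to\infty$, this is the case $\Phi=N$. If $\omega$ is constant, then $xB$ and $x\Delta$ are bounded by Lemma 7. On $\mathcal C$, the numbers $a_f-\epsilon_f=d_f-2-2b_f$ have sum zero, and those of odd faces are nonzero, so one of them is positive. Given the $b_f$, that face has type 0 with probability at least $1/(1+u\Delta)$, by (10). In that case $N\ge1$. This proves (15).

*Step 2: the law of $z$.* Complete the list of the $\pi_f$ with $E-F=V-2$ zeros. By (1), the resulting $E$ numbers $\pi_i$ have average $\pi$. Put
$$y=\frac{z-1}{1+(z-1)\pi},\qquad t_i=y(\pi_i-\pi),\qquad\chi=\sum_i(\pi_i-\pi)^2.$$
Then $g=\prod_i(1+t_i)$ and $\sum t_i=0$. By (13), the density of $y$ on $(-1/(1-\pi),1/\pi)$ is proportional to
$$\rho(y)=\frac{g\,\mathbb E_{x,z}[N\mathbf 1_{\mathcal C}]}{(1-y\pi)(1+y(1-\pi))}.$$

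For even $m$, we have $(p_0-p_1)(m)=\frac1{2\pi_0}\int_0^{2\pi_0}(x+2\cos\theta)^m(1-\cos\theta)\,d\theta\ge0$, where $2\pi_0$ is the period of the cosine. Thus $\pi_f\ge1/2$ for odd faces. Using the odd faces if $\pi<1/4$, and the added zeros otherwise, we get
$$16\chi\ge\min(V-2,\omega)\ge\max(1,\nu).$$
For $|y|\le1/(100\chi)$ we have $g\ge e^{-\chi y^2}\ge c$. So (14) and (15) give
$$\int\rho\ge c\,xB\,\chi^{-3/2}.\tag{16}$$

Let $\phi(t)=t-\log(1+t)$. Since $\phi(t)/t^2$ is decreasing, $\phi(t_i)\ge(\pi_i-\pi)^2\phi(|y|)$. Hence, for any set $I$ of at most two faces,
$$\frac g{\prod_{i\in I}(1+t_i)}\le e^2\exp\Big(-\phi(|y|)\sum_{i\notin I}(\pi_i-\pi)^2\Big).\tag{17}$$
We also have
$$\mathbb E_{x,z}[a_f(1-\epsilon_f)]=\mathbb E_x[a_f(1-\epsilon_f)]\frac{1-y\pi}{1+t_f},\qquad\mathbb E_{x,z}\epsilon_f\le\frac{1+y(1-\pi)}{1+t_f}.$$
We bound $\rho$ in three cases.

- If $y\ge0$, use the first formula and (17) with $I=\{f\}$, and sum over $f$.
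- If $y<0$ and some face $f_0$ has degree 1, then $1+t_{f_0}=1+y(1-\pi)$. Use the first formula with $I=\{f,f_0\}$.
- If $y<0$ and no face has degree 1, then $\omega\le2(V-2)$, so $\omega\le32\chi$. On $\mathcal C$ we have $N\le\sum_{f\text{ odd}}\epsilon_f$. Use the second formula with $I=\{f\}$, and recall that $xB\ge c$.

The sum in (17) is at least $\chi-2$. When $|y|>4/3$, it is also at least $1/16$. Indeed, either $\pi\ge1/4$ and an added zero contributes, or $y>0$ and an odd face outside $I$ contributes. In every case,
$$\rho(y)\le C\chi\,xB\,e^{-\chi\phi(|y|)/33}.$$
By (16), the density of $y$ is at most $C\chi^{5/2}e^{-\chi\phi(|y|)/33}$.

If $\omega\to\infty$, then $\chi\to\infty$, so $y\to0$ and $z\to1$. If $\omega$ is constant, then $\pi\to0$, the variables $y$ are tight, and their densities are uniformly bounded on $\{|y|\ge1/2\}$. Since $z=(1+y(1-\pi))/(1-y\pi)$, the variables $\log z$ are tight. □

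4.3. *Consequences.* Put $\lambda=N'/N$.

**COROLLARY 9.** (i) *We have $\lambda=O_P(1/x)$ and $A_i=O_P(x^i\sigma^2)$ for $i=0,1,2$.*

(ii) *Assume* (a) *and $\omega\to\infty$. Then $N'/B\to1$ and $N/(xB)\to1$ in probability. Moreover $A_i=\mathbb E_xA_i+o_P(x^i\sigma^2)$ and $\max_f(b_f+a_f/x)=o_P(\sigma)$.*

(iii) *Assume* (a) *and that $\omega$ is constant. Then $J=o_P(E)$. With probability tending to 1, all odd faces have $a_f=0$ and all even faces have $a_f\le2$.*

PROOF. Let $\Phi$ be one of $N'$, $N/x$ and $A_i/x^i$. It is a sum of one-face terms of degree $r\le2$ in $(b_f,a_f/x)$. Biasing by a one-face term modifies only that face, so (11) gives
$$\frac{\mathbb E_x[N\Phi]}{\mathbb E_xN}=\mathbb E_x\Phi+O(\Theta^r),\qquad\frac{\mathbb E_x[N\Phi^2]}{\mathbb E_xN}\le(\mathbb E_x\Phi+C\Theta^r)^2.$$
Part (i) follows from Proposition 8, Lemma 7 and Markov's inequality. The laws of large numbers in (ii) follow from Chebyshev's inequality. The same argument and (6) give
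$$\sum_f\big((b_f)_3+(a_f)_3/x^3\big)=O_P(\Theta\sigma^2+\Theta^3),$$
which bounds the maximum.

In (iii), $x\Delta\to0$ and $x\Xi$ is bounded. Apply Proposition 8 to $J$, whose $\mathbb P_x$-mean is $\pi E$, and to $\Phi=\sum_{f\text{ odd}}a_f+\sum_f(a_f)_3$. By (6), $\mathbb E_x[N\Phi]\to0$, while $\mathbb E_xN\ge c$. □

## 5. Convergence of the reduced trees.

5.1. *Uniform one-type forests.* The following facts are close to results of [17]. The description of the line in (ii) is of the birthday type used in [6].

**LEMMA 10.** *Take a uniform forest with a fixed number of trees, on nodes having $k_w$ slots. Put $K=\sum k_w$ and $\tau^2=\sum k_w(k_w-1)$, and assume that $\max k_w=o(\tau)$.*

(i) *With probability tending to 1, one tree carries all but $o(\tau^2)$ of the sum $\tau^2$ and contains a given bounded set of nodes. None of these nodes is an ancestor of another, and no three of them lie above three different slots of one node.*

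(ii) *Suppose that there is one tree. Order its slots uniformly as $s_1,s_2,\dots$, and let $H$ be maximal such that $s_1,\dots,s_H$ belong to distinct nodes. The line of a given leaf is distributed as $(s_1,\dots,s_H)$. The heights of the last common ancestors of $q$ given leaves, multiplied by $\tau/(2K)$, converge to $(\min_{[U_l,U_{l'}]}\mathrm e)$, jointly with the order of these leaves.*

PROOF. By (F2), the walk in (F1), divided by $\tau$, converges to a Brownian bridge. The positions of the given nodes converge jointly to independent uniform times. The partial sums of $k_w(k_w-1)/\tau^2$ become linear.

The bridge has a unique minimum. So all trees but one occupy a vanishing fraction of the positions, and the walk $W$ of the remaining tree satisfies $W/\tau\to\mathrm e$ by Vervaat's theorem [23].

The value $W(w)$ counts the slots to the right of the line of $w$. The minimum of $W$ between two nodes is within $\max k_w$ of its value at their last common ancestor. Part (i) follows, since the local minima of $\mathrm e$ are distinct and uniform times are not one-sided minima.

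By (F1), a line with $H$ slots and $r$ unused slots along it has probability $r(K-H-1)!/K!$. This is the law stated in (ii). The number of slots to the right of a uniform slot, in its own node, has mean $\tau^2/(2K)$ and mean square $o(\tau^3/K)$. By (F2),
$$W(w)=|w|\tau^2/(2K)+o_P(\tau)$$
along the line, uniformly up to height $tK/\tau$, for every $t$. Since $\max W=O_P(\tau)$, we get $H=O_P(K/\tau)$, and (ii) follows. □

5.2. *The sizes of the clusters.*

**LEMMA 11.** *If $V\to\infty$, then $\tau=O_P(\sigma)$. If* (a) *holds and $\omega\to\infty$, then $\tau/\sigma\to2$ and $\max k_w/\sigma\to0$ in probability.*

PROOF. If $\omega=0$, then $\tau=\sigma$. Otherwise, condition on the configuration. Put $\xi_f=b_f+\lambda(a_f-\epsilon_f)$ for faces, and $\xi=-1$ for leaves. The sum of $\xi$ over a node $w$ of $T^\circ$ is $k_w-1$. Its sum over the faces of type 1 is $N'-\lambda N=0$. On $\mathcal C$ we have $\sum(a_f-\epsilon_f)^2=A_2+2N$, and expanding the squares gives
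$$\sum\xi^2=1+A_0+2\lambda A_1+\lambda^2A_2.\tag{18}$$

Order the $K+1$ nodes of type 0 uniformly. This orders the nodes of $T^\circ$ uniformly; let $X(t)$ be the sum of $k_w-1$ over the first $\lfloor t(K+1)\rfloor$ of them. It also orders the $N$ trees formed by the faces of type 1. By (F1), the depth-first list of these faces is a cyclic shift of an independent uniform ordering.

Thus $X(t)$ is a partial sum of $\xi$ in the first ordering, plus the sum of $\xi$ over a cyclic interval of the second. By (F2), $\mathbb EX(1/2)^2\le C\sum\xi^2$. On the other hand, given the clusters, $X(1/2)$ has variance at least $c\tau^2$. The first assertion follows from (18) and Corollary 9(i).

Now assume (a) and $\omega\to\infty$. By Corollary 9(ii) and (9), we have $\sum\xi^2\sim4\sigma^2$ and $\max|\xi|=o(\sigma)$ in probability. Moreover, $\max a_f=o_P(N)$ and
$$\sum_f\epsilon_f(a_f-1)^2\le A_2+N=o_P(N^2).$$
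By (F2), the first $t(K+1)$ nodes of type 0 carry $(t+o_P(1))N$ trees, and these contain $(t+o_P(1))J$ faces, uniformly in $t$. Likewise, the shift in (F1), divided by $J$, is asymptotically uniform and independent of both orderings.

A Brownian bridge is invariant under an independent cyclic shift. Hence $X/\sigma$ converges to a sum of two independent Brownian bridges with total variance 4; we pass to a subsequence to fix the two variances. Since $\sum_w(k_w-1)^2=\tau^2+1$, the converse in (F2) concludes the proof. □

5.3. *Proof of Theorem 4 when $\omega\to\infty$.* Let
$$\Gamma=\sum_{s\text{ down}}Y_s^2+\lambda\sum_{s\text{ flat}}Y_s^2,$$
and define $\Gamma_4$ similarly with fourth powers.

Mark one letter in a uniformly ordered word. Suppose that $j$ of the other letters are nonzero, and that their sum is $\delta$. Two of them lie on the same side of the mark with probability $2/3$. Therefore
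$$\mathbb EY^2=\frac{2j+\delta^2}{12},\qquad\mathbb EY^4\le Cj^2,\tag{19}$$
where the second bound follows from (F2), since $|\delta|\le2$. The resulting values of $\mathbb EY^2$ are:

| | nonfinal down slot | flat slot |
|---|---|---|
| type 0 | $(b+1)/3$ | $(4b+3)/12$ |
| type 1 | $(4b-1)/12$ | $b/3$ |

Given the configuration, $\Gamma$ thus has mean $(A_0+\lambda A_1)/3-N'/6$. The mean of $\Gamma_4$ is at most $C\max k_f\,(A_0+\lambda A_1+N')$. The variance of $\Gamma$ is at most $\max(b_f+\lambda a_f)$ times the mean of $\Gamma_4$. By Corollary 9(ii) and (9),
$$\Gamma=\tfrac23\sigma^2+o_P(\sigma^2),\qquad\Gamma_4=o_P(\sigma^3).\tag{20}$$

Condition now on the words, and order the down slots uniformly as $s_1,s_2,\dots$. Let $y(s)$ be the sum of $Y^2$ over $s$ and the flat slots leading to it from the root of its cluster. With $H$ as in Lemma 10 for $T^\circ$, we claim that for every $t$,
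$$\max_{l\le H\wedge(tK/\sigma)}\Big|\sum_{l'\le l}y(s_{l'})-\frac{l\,\Gamma}K\Big|=o_P(\sigma).\tag{21}$$

We explore as follows, starting from $s_1$. If the current slot belongs to a face of type 1, move to the flat slot that holds this face. If it belongs to a face of type 0, move to the next $s_l$. No face is met twice before we reach $s_{H+1}$.

Let $\mathbb Q$ be the law of the exploration in which the flat slots are instead taken from an independent uniform ordering. Consider a history with $i<J$ flat slots and no repeated face. By (F1), the ratio of its true probability to its $\mathbb Q$-probability is
$$\frac{r\,(J-i-1)!}{N\,(J-1)!}\,(J)_i=\frac rN\cdot\frac J{J-i},\tag{22}$$
where $r$ counts the free flat slots already connected to a face of type 0. We have $r\le N+r'$. Here $r'$ adds $a_f$ for each face of type 1 met through a down slot, and $a_f-1$ for each one met through a flat slot.

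Put $l_0=\lfloor tK/\sigma\rfloor$ and $i_0=\lceil2t\lambda J/\sigma\rceil$. Then $i_0=o(J)$, because $x\sigma\to\infty$. We first work under $\mathbb Q$, and apply (F2), recalling that $N'/\sigma\to\infty$.

- Among the first $l\le l_0$ down slots, $lN'/K+o_P(N'/\sigma)$ belong to faces of type 1.
- Among the first $i\le i_0$ flat slots, $iN/J+o_P(N'/\sigma)$ belong to faces of type 0.

So, uniformly in $l\le l_0$, the exploration of $s_1,\dots,s_l$ uses $l\lambda J/K+o_P(\lambda J/\sigma)$ flat slots. Applying (F2) to the weights $Y_s^2$, and using (20), gives (21) under $\mathbb Q$. The mean of $r'$ over $l_0$ down slots and $i_0$ flat slots is at most
$$\frac{l_0A_1}K+\frac{i_0A_2}J=O(x\sigma)=o(N).$$

Fix $\eta>0$. Stop the exploration when $r'>N$, when $i_0$ flat slots have been used, or when the error in (21) exceeds $\eta\sigma$. Up to and including that step, (22) is at most 6, because $\max a_f\le N$. The true probability of stopping within the first $H\wedge l_0$ lines therefore tends to 0. This proves (21).

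By Lemma 11, we may apply Lemma 10(ii) to $T^\circ$, conditionally on the clusters. Heights are then asymptotic to $K/\sigma$ times the corresponding values of $\mathrm e$. By (20) and (21), $Q$ is asymptotic to $2\sigma^2/(3K)$ times the height, uniformly along each line. Also, (21) gives $\max y(s_l)=o_P(\sigma)$ along the line. This bounds the $Y_s^2$, and it allows us to replace a common ancestor in $T^\circ$ by the common ancestor in $T$. □

5.4. *Proof of Theorem 4 when $\omega$ is constant.* Write $\omega=2r$. By Corollary 9(iii), $K/E\to1$ in probability, and $K\le E$. Up to a vanishing error in total variation, we may therefore drop the weight $1/K$. We may also condition on the event in Corollary 9(iii). Call such trees *good*.

In a good tree, an odd face of degree $2k+1$ has type 1 and $k$ down slots. An even face of degree $2k$ is of one of three kinds:

- $(\epsilon,a)=(0,0)$, with $k$ slots;
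- $(\epsilon,a)=(1,1)$, with $k$ slots;
- $(\epsilon,a)=(0,2)$, with $k+1$ slots. We call such a face a *summit*.

There are $r$ summits, because $\sum(a_f-\epsilon_f)=0$. In each of the three cases, exactly $\binom{2k-1}k$ words are compatible with given positions of the flat slots. So the good tree, stripped of its words, is uniform.

Remove the final slot of each summit. List the detached subtrees after the root component, in the order of the numbers of their summits. This gives a one-type forest with $r+1$ trees, in which face $f$ has $\lfloor d_f/2\rfloor$ slots. The operation is injective, since a slot is flat if and only if the subtree it holds contains an odd number of odd faces.

We have $x\Delta\to0$ and $\mathbb P_x(a\ge1)\le xm$. Hence $\varsigma_d(x)\sim\varsigma_d(0)$ uniformly over the even faces, while the odd faces contribute $o(\sigma^2)$ to (2). Lemma 10 thus applies to uniform forests of this kind, with $\tau\sim\sigma$.

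Let $\mathcal G$ be the set of forests in which the odd faces all lie in the first tree, and in the position described in Lemma 10(i). By the parity rule, every forest in $\mathcal G$ comes from a good tree. By symmetry among the trees, its uniform probability tends to $1/(r+1)$.

When $r\geq1$, the root component of a good tree contains a summit, and hence an odd face. So a forest outside $\mathcal G$ that comes from a good tree violates the conclusion of Lemma 10(i). Such forests are negligible.

We conclude that, with high probability, the first tree $T'$ contains the leaves $1,\dots,q$ and almost all of $\tau^2$. Given the other trees, $T'$ is asymptotically uniform in total variation. When $\omega=0$ the same holds trivially, with $T'=T$.

For each slot $s$ of an even face of degree $2k$, introduce independent variables $Y_s^0$ and $Y_s^1$. The first has the law of $Y_s$ when the face has no flat slot. The second has the law of $Y_s$ when $s$ is its only flat slot. Put $Y_s^e=0$ on odd faces. By (19), for $e=0,1$,
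$$\sum_{s\in f}\mathbb E(Y_s^e)^2=\frac{k(k-1)}3,\qquad\sum_{s\in f}\mathbb E(Y_s^e)^4\le Ck(k-1)^2.$$
Let $K'$ be the number of slots of $T'$. By (F2) and Lemma 10(ii), the sum of $(Y_s^e)^2$ over the first $l$ slots of the line of a leaf is $l\sigma^2/(3K')+o_P(\sigma)$, uniformly in $l$.

At most $\omega$ faces on this line are odd or have an odd face above a slot off the line. Each of them contributes $O_P(\Delta)=o_P(\sigma)$ to $Q$. Between two consecutive such faces, the parity of the number of odd faces above is constant. On each such stretch we may therefore take $Y_s=Y_s^e$ with a single value of $e$.

Hence $Q(w)=|w|\sigma^2/(3K')+o_P(\sigma)$ uniformly along the line, and the largest $Y_s^2$ is $o_P(\sigma)$. Lemma 10(ii) concludes the proof. □

## 6. Tightness of the label process.

We prove Proposition 5. Clusters with $k_w=1$ are black leaves of the mobile. They affect neither the labels nor the order of the leaves of $T$, so we erase them. The tree $T^\circ$ remains uniform given its nodes. It now has $P\le\tau^2+1$ nodes, at least half of which are leaves.

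6.1. *Labels around a cluster.* Condition on $T^\circ$ and on the set of faces in each cluster. The clusters are then independent. A cluster with $k_w=k$ is a uniform dissected $2k$-gon, with independent, uniform, balanced signs on the outer sides of each face, conditioned on its root side being down. This conditioning has probability $1/2$.

Before the conditioning, (F2) shows that the sum $S$ of any $j$ given signs satisfies $\mathbb Ee^{\theta S}\le e^{\theta^2j/2}$. Let $X_i$ be the label of the $i$th white vertex after the parent, minus the label of the parent. If $X_i\ge y\geq1$, the first $2i+y$ signs sum to at least $y$. If $X_i\le-y$, the first $2i-y+1$ signs sum to less than $-y$. Thus
$$\mathbb P(|X_i|\ge y)\le4e^{-y^2/(4i+2y)}.$$
The law of the cluster is invariant under moving the root to the next down side. So the increments of $X$ are cyclically stationary, and therefore centered. Consequently, the label difference between two white vertices of a cluster is centered, and its squared $L^p$ norm is at most $C_p$ times the length of either arc between them.

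6.2. *A Hölder bound.* Let $W(i)$ be the depth-first walk of $T^\circ$. In the mobile, it is the total length of the arcs to the right of the ancestral line of the $i$th white corner. Let $\widetilde W(i)$ be the same quantity for the left arcs. By mirror symmetry, the time reversal of $\widetilde W$ has the law of $W$.

For $i<i'$, the difference $\ell_i-\ell_{i'}$ is a sum of conditionally independent centered terms, one for each black vertex on the path between the two corners. Use right arcs on the way down from $i$, and left arcs on the way up to $i'$. The Marcinkiewicz–Zygmund inequality gives, under the conditioning of Section 6.1,
$$\|\ell_i-\ell_{i'}\|_p^2\le C_p\Big(W(i)-\min_{[i,i']}W+\widetilde W(i')-\min_{[i,i']}\widetilde W\Big).\tag{23}$$

Put $\bar\tau^2=\tau^2+1$. Before the shift in (F1), let $S$ be the increment of the walk over a window of $\delta P\geq 1$ steps. The steps are at least $-1$. By (F2), with $\theta=1/(\bar\tau\sqrt\delta)\le1$, we have $\mathbb Ee^{-\theta S}\le e^2$. Hence
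$$\mathbb P(S\le-A\bar\tau\delta^{1/3})\le\exp(2-A\delta^{-1/6}).$$
Sum this bound over the dyadic windows. An interval is a union of at most two dyadic windows per scale, and the shift splits an interval into at most two pieces. So, with probability tending to 1 as $A\to\infty$, uniformly in $n$, the right side of (23) is at most $C_pA\bar\tau((i'-i)/P)^{1/3}$ for all $i<i'$.

Kolmogorov's criterion with $p>6$ shows that the labels of the corners, divided by $\sqrt{\bar\tau}$, are tight as continuous processes. By Lemma 11, the same holds after division by $\sqrt\sigma$.

6.3. *End of the proof.* By (F1) and (F2), the leaves are asymptotically evenly spread among the $P$ nodes. This proves (i), and (ii) follows from (4). It also shows, by (4), that every white corner is within distance $o_P(\sqrt\sigma)$ of the next leaf, uniformly.

Let $w$ be a node of type 0, corresponding to a corner of a white vertex $v$. The last leaf above $w$ is $v$, and the first is the next leaf after that corner. This proves (iii) for such nodes.

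Let $w$ be a face of type 1 with at least one leaf above it. These leaves lie above a run of consecutive down slots of its cluster. The parent edge of $w$ joins the two ends of the arc of the cluster that carries these slots. Each end is linked to the white vertex of the nearest of these slots by at most one down side and a run of up sides. The length of such a run is at most $1+\max_i|\ell_{i+1}-\ell_i|=o_P(\sqrt\sigma)$. The previous case now gives (iii). □

## 7. Necessity, and Boltzmann maps.

7.1. *End of the proof of Theorem 1.* The implication (b)⇒(c) is the theorem of [14]. Assume (c). Clearly $V\to\infty$ and $c_n\to0$.

We first show that if rescaled planar maps converge to a topological sphere, then the largest diameter of a face boundary tends to 0. Otherwise, along a subsequence, there are four vertices $w_1,\dots,w_4$, in cyclic order on one face, that converge to distinct points. In the sphere, there are disjoint arcs joining the first point to the third and the second to the fourth. Approximate these arcs by fine chains of vertices, and join consecutive vertices by geodesics. For large $n$, this gives disjoint paths from $w_1$ to $w_3$ and from $w_2$ to $w_4$, which contradicts planarity.

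By Skorokhod's theorem, the largest diameter of a face is therefore $o_P(\operatorname{diam}M)$. By Proposition 5, it is $o_P(\sqrt\sigma)$.

Suppose now that $\Delta\ge\delta\,\Xi$ along a subsequence, for some $\delta>0$, and let $f$ have degree $\Delta$. We claim that $b_f\ge c\sigma$ with probability bounded away from 0.

If $\omega$ is constant, then $b_f\ge\lfloor m_f/2\rfloor-\omega/2$ on $\mathcal C$, and $\sigma\le\Xi$, which proves the claim. If $\omega\to\infty$, then (6) and (7) give $\mathbb E_xb_f\ge c\sigma$. By Proposition 8 and Lemma 6, with high probability,
$$\mathbb E[b_f\mid z]\ge c\sigma,\qquad\mathbb E[b_f^2\mid z]\le C\sigma^2.$$
The claim follows from the Paley–Zygmund inequality.

Given the configuration, the nonzero letters of $f$ are uniformly ordered. By (F2), the range of the labels on $f$ is of order $\sqrt{b_f}$. Labels are distances to $v_*$, so $f$ has diameter at least $c\sqrt\sigma$ with probability bounded away from 0. This contradiction proves (a). □

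7.2. *Proof of Corollary 2.* Given its face degrees, the Boltzmann map is uniform and its distinguished vertex is uniform. It is therefore enough to prove a law of large numbers for the degrees.

The numbers $R$ and $S$ are the total weights of the trees of Section 2.2, with unnumbered nodes, whose root slot is respectively down or flat. After normalization, these are two-type Galton–Watson trees. Put
$$\alpha=\sum_dq_d(d-1)R^{d/2-1}p_0(d-2),\qquad\beta=\sum_dq_d(d-1)R^{d/2-1}p_1(d-2).$$
Criticality means that $\alpha+\beta=1$. If $x=0$, there are no flat slots. Otherwise $\beta>0$. The mean numbers of down and flat slots are then $(\alpha,x\beta)$ for a node of type 0 and $(\beta/x,\alpha)$ for a node of type 1.

So a cluster is a subcritical tree, and a node of $T^\circ$ contains on average $x$ faces of type 1 and one down slot. On average it contains $\mu_d$ faces of degree $d$, whose words are distributed according to $\mathbb P_x$. Its total degree has finite variance. It is a leaf with probability $1/R$, and therefore
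$$\sum_d\mu_d\,\mathbb E_x[b\text{ for degree }d]=1/R.\tag{24}$$

Let $(S_j,H_j)$ be the random walk that adds, over independent nodes of $T^\circ$, the quantity $k_w-1$ and the chosen size (faces, leaves or edges). Its drift is $(0,\kappa)$, and its steps have finite variance. When we count vertices, we replace $n$ by $n-1$. By the cycle lemma, an event $\mathcal A$ that depends on the multiset of nodes satisfies
$$\mathbb P(\mathcal A,\ \text{size}=n)=\sum_j\frac1j\,\mathbb P(\mathcal A,\ S_j=-1,\ H_j=n).$$

Suppose that the step law is not carried by a line. By the lattice local limit theorem, the total sum is at least $cn^{-3/2}$ for large admissible $n$. The same theorem gives $\sup_y\mathbb P((S_j,H_j)=y)\le C/j$.

Apply this bound to one half of the steps and Chebyshev's inequality to the other half. We obtain $\mathbb P(S_j=-1,H_j=n)\le C(n-\kappa j)^{-2}$. So the values $|n-\kappa j|>A\sqrt n$ carry a fraction $O(1/A)+o(1)$ of the total. For the other values, an event of vanishing probability that involves only half of the steps contributes $o(n^{-3/2})$.

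If the step law is carried by a line, then $j$ is determined by $n$, and the same argument applies in dimension one. In both cases, the weak law of large numbers holds under the conditioning, for every integrable statistic of the nodes.

The Boltzmann law is obtained from this one by biasing by $E/K$, apart from the one-vertex maps. To control the bias when $S>0$, note that the right side of the equation for $S$ decreases strictly when $R$ is halved. Hence, for some $\theta>0$, the pair $(R/2,S)$ is a supersolution of the system in which nodes of type 0 and 1 receive extra weights $1/2$ and $e^\theta$. The weights $2^{-K}e^{\theta J}$ are thus summable over trees of either type.

For large $A$, it follows that the maps of size $n$ with $J\ge AK$ have exponentially small total weight. This includes the one-vertex maps, which are pairs of flat trees. On the other maps, $1\le E/K\le1+A$, so the law of large numbers transfers.

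In probability, then, the number of faces of degree $d$ is $n\mu_d/\kappa+o(n)$, and
$$\sum_f d_f^2\sim \frac n\kappa\sum_d d^2\mu_d,\qquad V\sim \frac n{\kappa R}.$$
This implies $\Delta=o_P(\sqrt n)$. By (24) and the strict monotonicity shown in Section 2.4, the solution of (1) converges to $S/\sqrt R$. Since $\varsigma_d$ is continuous and at most $d^2$, we get $\sigma^2\sim n\kappa^{-1}\sum\mu_d\varsigma_d(x)$. Theorem 1, applied conditionally on the degrees, concludes the proof. □

## REFERENCES

[1] ADDARIO-BERRY, L. and ALBENQUE, M. (2021). Convergence of non-bipartite maps via symmetrization of labeled trees. *Ann. H. Lebesgue* **4** 653–683.

[2] ADDARIO-BERRY, L., BELTRAN, P., STUFLER, B. and THÉVENIN, P. (2025). Scaling limits of multitype Bienaymé trees. arXiv:2507.23241.

[3] BETTINELLI, J. (2020). Slit-slide-sew bijections for bipartite and quasibipartite plane maps. *Electron. J. Combin.* **27** P3.4.

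[4] BETTINELLI, J., JACOB, E. and MIERMONT, G. (2014). The scaling limit of uniform random plane maps, via the Ambjørn–Budd bijection. *Electron. J. Probab.* **19** no. 74.

[5] BOUTTIER, J., DI FRANCESCO, P. and GUITTER, E. (2004). Planar maps as labeled mobiles. *Electron. J. Combin.* **11** R69.

[6] CAMARRI, M. and PITMAN, J. (2000). Limit distributions and random trees derived from the birthday problem with unequal probabilities. *Electron. J. Probab.* **5** no. 2.

[7] CRAVEN, T. and CSORDAS, G. (2004). Composition theorems, multiplier sequences and complex zero decreasing sequences. In *Value Distribution Theory and Related Topics* 131–166. Kluwer, Boston.

[8] CURIEN, N., MIERMONT, G. and RIERA, A. (2025). The scaling limit of planar maps with large faces. arXiv:2501.18566.

[9] HOEFFDING, W. (1963). Probability inequalities for sums of bounded random variables. *J. Amer. Statist. Assoc.* **58** 13–30.

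[10] JANSON, S. and STEFÁNSSON, S. Ö. (2015). Scaling limits of random planar maps with a unique large face. *Ann. Probab.* **43** 1045–1081.

[11] KALLENBERG, O. (1973). Canonical representations and convergence criteria for processes with interchangeable increments. *Z. Wahrsch. Verw. Gebiete* **27** 23–36.

[12] LE GALL, J.-F. (2007). The topological structure of scaling limits of large planar maps. *Invent. Math.* **169** 621–670.

[13] LE GALL, J.-F. (2013). Uniqueness and universality of the Brownian map. *Ann. Probab.* **41** 2880–2960.

[14] LE GALL, J.-F. and PAULIN, F. (2008). Scaling limits of bipartite planar maps are homeomorphic to the 2-sphere. *Geom. Funct. Anal.* **18** 893–918.

[15] MARCKERT, J.-F. and MIERMONT, G. (2007). Invariance principles for random bipartite planar maps. *Ann. Probab.* **35** 1642–1705.

[16] MARZOUK, C. (2018). Scaling limits of random bipartite planar maps with a prescribed degree sequence. *Random Structures Algorithms* **53** 448–503.

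[17] MARZOUK, C. (2022). On scaling limits of random trees and maps with a prescribed degree sequence. *Ann. H. Lebesgue* **5** 317–386.

[18] MARZOUK, C. (2022). Scaling limits of random looptrees and bipartite plane maps with prescribed large faces. arXiv:2202.08666.

[19] MIERMONT, G. (2006). An invariance principle for random planar maps. In *Fourth Colloquium on Mathematics and Computer Science* 39–57. DMTCS, Nancy.

[20] MIERMONT, G. (2013). The Brownian map is the scaling limit of uniform random plane quadrangulations. *Acta Math.* **210** 319–401.

[21] PITMAN, J. (1997). Probabilistic bounds on the coefficients of polynomials with only real zeros. *J. Combin. Theory Ser. A* **77** 279–303.

[22] PITMAN, J. (2006). *Combinatorial Stochastic Processes. Lecture Notes in Math.* **1875**. Springer, Berlin.

[23] VERVAAT, W. (1979). A relation between Brownian bridge and Brownian excursion. *Ann. Probab.* **7** 143–149.
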